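\documentclass[10pt,letterpaper,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cN}{\mathcal N}
\newcommand{\cV}{\mathcal V}
\newcommand{\im}{\mathrm i}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Hess}{Hess}

\title{Wigner crystallization of the one-dimensional quantum Riesz gas}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The one-dimensional quantum Riesz gas consists of spinless fermions that repel through the potential $g|x|^{-s}/s$, $s>-1$, in a neutralizing background. We determine when it crystallizes. At every density and coupling, translation symmetry is broken in the ground state if and only if $s<1$, and at positive temperature if and only if $s<0$. For the Coulomb potential $g/|x|$ at unit density, the ground-state variance of the number of particles in an interval of length $R$ is asymptotic to $\frac2\pi\sqrt{(\log R)/g}$.
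\end{abstract}
\maketitle

\section{Introduction and the main theorems}

\subsection{Preface}

Wigner \cite{Wig34} predicted that electrons in a uniform background can form a crystal. Proving that a translation-invariant system in the continuum does so is a long-standing problem, especially for quantum particles; see the surveys \cite{BlL15,Lew22}. The main solved case is the one-dimensional jellium, whose pair potential is $-|x|$. The classical jellium is periodic at every temperature \cite{Kun74,AM80,AGL01}. For fermions, Brascamp and Lieb \cite{BL75} proved periodicity at low density, and Jansen and Jung \cite{JJ14} proved symmetry breaking at all densities and positive temperatures. These results rest on an identity special to $-|x|$: the energy of an ordered configuration is the sum of the squared distances from the particles to their lattice sites.

The jellium is the endpoint $s=-1$ of the family of Riesz potentials $|x|^{-s}/s$, which includes the logarithm at $s=0$ and the Coulomb potential at $s=1$. For $s>-1$ no term of the energy ties a particle to a site, and order must survive sound waves of arbitrarily low frequency. In the harmonic approximation with $s<1$, these have frequency of order $|k|^{(1+s)/2}$. This suggests a crystal for $s<1$ at zero temperature and for $s<0$ at positive temperature. For the borderline Coulomb gas, Schulz \cite{Sch93} argued by bosonization that the mean square relative displacement at distance $R$ grows like $\sqrt{\log R}$. It is not evident that such approximations are reliable at weak coupling, where a particle wanders over many lattice spacings. Even for classical particles with $-1<s<0$, the simulations of Lelotte \cite{Lel23} suggest melting at a finite temperature. For classical particles with $0<s<1$, Boursier \cite{Bou21} proved that the number variance is of order $R^s$, together with a central limit theorem. We know of no proof of crystallization for the quantum gas with any $s>-1$, at any density.

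We show that the harmonic approximation gives the correct thresholds at every coupling. The model is defined in Section \ref{sec:def}. It has $N$ particles at unit density, coupling constant $g$ and inverse temperature $\beta$, and $\beta=\infty$ denotes the ground state. Let $D_n$ be the distance from a uniformly chosen particle to its $n$th neighbor on the right.

\begin{theorem}\label{thm:main}
Fix $s>-1$, $g>0$ and $\beta\in(0,\infty]$.
\begin{enumerate}
\item Suppose that
\begin{equation}\label{eq:C}
\beta=\infty\ \text{ and }\ s<1,\qquad\text{or}\qquad \beta<\infty\ \text{ and }\ s<0 .
\end{equation}
Then every limit state of the quantum Riesz gas is crystalline. Moreover, put $\alpha^2=g^{-1/2}+(\beta g)^{-1}$. There are $C_s,c_s>0$, depending only on $s$, such that for all large $N$, all $n\ge1$ and all $t\ge0$,
\begin{equation}\label{eq:tails}
\PP_N\big(|D_n-n|\ge t\alpha\big)\le C_se^{-c_st},\qquad
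\E_N\Big|\frac1N\sum_{j=1}^Ne^{2\pi\im x_j}\Big|^2\ge1-C_s\alpha^2 .
\end{equation}
\item If \eqref{eq:C} fails, then no limit state has a periodic component.
\end{enumerate}
\end{theorem}

When a long-range gas does not crystallize, we find the exact size of its fluctuations. Let $\cN_R$ be the number of particles in $[0,R)$, and set
\begin{gather}
K(k)=4g(s+1)\sum_{n\ge1}\frac{\sin^2(kn/2)}{n^{s+2}},\qquad
G_\beta(K)=\frac{\coth(\beta\sqrt{2K}/2)}{\sqrt{2K}},\label{eq:KG}\\
\cV(R)=\frac1{2\pi}\int_{-\pi}^{\pi}4\sin^2(kR/2)\,G_\beta(K(k))\,dk ,\nonumber
\end{gather}
with $\coth\infty=1$. For integer $R$, this is the variance of the relative displacement at distance $R$ in the harmonic chain.

\begin{theorem}\label{thm:var}
Suppose that $s\le1$ and that \eqref{eq:C} fails. Then
\[
\lim_{R\to\infty}\limsup_{N\to\infty}\left|\frac{\Var_N(\cN_R)}{\cV(R)}-1\right|=0 .
\]
In particular, in the ground state of the Coulomb gas $(s=1)$, the number variance is asymptotic to $\frac2\pi\sqrt{(\log R)/g}$.
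\end{theorem}

For $\beta<\infty$, the function $\cV(R)$ is asymptotic to $2\log R/(\pi^2\beta g)$ if $s=0$, is of order $R^s$ if $0<s<1$, and is asymptotic to $R/(2\beta g\log R)$ if $s=1$.

Our starting point is an idea that Huang and Yang \cite{HY26} used for the half-space Airy line ensembles, following Wu \cite{Wu}. Gaussian paths observed on a time grid and confined to a Weyl chamber have a log-concave law. This property survives marginals and limits, and it turns a weak moment bound into an exponential tail. Log-concavity of fermionic path integrals was already used for the jellium in \cite{BL75}. In \cite{HY26} the weak bound comes from an explicit correlation kernel. We have no such formula, but cyclic symmetry gives one exact fact: $\E_ND_n=n$. Log-concavity promotes this to a bound on $\E_ND_n^{s+2}$, which controls the mean compliance of the spring between two particles at lag $n$. The Brascamp--Lieb inequality then compares the gas with a harmonic chain built from these springs. A second use of log-concavity turns the resulting variance bound into the tail bound in \eqref{eq:tails}. Convexity in the spacings is also central to \cite{Bou21}, and Magazinov and Peled \cite{MP22} treat degenerate Hessians as random electrical networks. For the converse statements we make rigorous the arguments of Mermin \cite{Mer68} and Pitaevskii and Stringari \cite{PS91}, using the third-moment sum rule \cite{Puf65} and local translations as in \cite{FP81}.

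Two finer questions are not settled here. Symmetry breaking holds at every coupling, but \eqref{eq:tails} yields a Bragg peak of the one-particle density only when $\alpha$ is small. For the Coulomb gas, we obtain the fluctuations behind Schulz's prediction, but not his formula for the decay of the pair correlation.

\subsection{Definition of the quantum Riesz gas}\label{sec:def}

For $x>0$, let $W(x)=gx^{-s}/s$ if $s\ne0$ and $W(x)=-g\log x$ if $s=0$. In both cases $W''(x)=g(s+1)x^{-s-2}$.

\begin{definition}\label{def:gas}
Let $N\ge3$ be odd and $\mathbb T=\R/N\Z$. The periodic Riesz potential is the even $N$-periodic function $w$ with
\[
w''(x)=\sum_{m\in\Z}W''(|x+mN|),\qquad 0<x<N .
\]
It is determined up to an additive constant, which accounts for the background and plays no role. The Hamiltonian is the form sum
\[
H=-\sum_{j=1}^N\partial_{x_j}^2+\sum_{1\le i<j\le N}w(x_i-x_j)
\]
on antisymmetric functions in $L^2(\mathbb T^N)$. We write $\langle\cdot\rangle$ for the Gibbs state at inverse temperature $\beta$, or for the ground state if $\beta=\infty$. The law of the positions in this state, lifted to an $N$-periodic subset of $\R$, is denoted by $\PP_N$.
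\end{definition}

Odd $N$ is the usual closed-shell condition, and we show below that it makes the ground state unique. Unit density is no restriction: by scaling, density $\rho$ amounts to replacing $(g,\beta)$ by $(g\rho^{s-2},\beta\rho^2)$. Each $\PP_N$ is invariant under the maps $\tau_a$ that move all points by $-a$, and it has intensity one. The sequence $(\PP_N)$ is therefore tight in the vague topology.

\begin{definition}
A \emph{limit state} is a weak limit point $\PP$ of $(\PP_N)$. It has a \emph{periodic component} if there are $\lambda\ne0$ and a nonzero $f\in L^2(\PP)$ such that $f\circ\tau_a=e^{\im\lambda a}f$ almost surely for every $a\in\R$. It is \emph{crystalline} if this holds with $\lambda=2\pi$ and $|f|=1$.
\end{definition}

This is the notion of symmetry breaking in \cite{AGL01}. Conditioning a crystalline state on $f$ writes it as a uniform mixture of mutually singular translates of a state of period one.

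We label the particles in increasing order and write $x_j=j+X+u_j$, where $X\in\R$ and $u$ belongs to $\mathsf E=\{u\in\R^{\Z/N\Z}:\sum_ju_j=0\}$. For $j\in\Z$ and $n\ge0$, put
\[
D_{j,n}=n+u_{j+n}-u_j,\qquad D_n=D_{0,n},\qquad Y_n=D_n-n .
\]
The ordering means that $u$ lies in the bounded open simplex $\Omega=\{u\in\mathsf E:D_{j,1}>0\text{ for all }j\}$. Let $(Tu)_j=u_{j+1}$. Under any $T$-invariant law, $D_{j,n}$ is distributed as $D_n$, and $\E D_n=n$.

Constants $C,c>0$ depend only on $s,g,\beta$, and $C_s,c_s>0$ depend only on $s$. For $0<k\le\pi$, let
\begin{equation}\label{eq:Lambda}
\Lambda(k)=gk^2\sum_{1\le n\le\pi/k}n^{-s}\ \asymp\
\begin{cases}gk^{1+s},&s<1,\\ gk^2\log(2\pi/k),&s=1,\\ gk^2,&s>1,\end{cases}
\end{equation}
with implied constants depending only on $s$. Splitting the sums at $n=\pi/k$ shows that
\begin{equation}\label{eq:KLambda}
K(k)\asymp\sum_{n\ge1}W''(n)\min(1,k^2n^2)\asymp\Lambda(k).
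\end{equation}
The function $G_\beta(K)$ decreases in $K$, the function $KG_\beta(K)$ increases, and
\begin{equation}\label{eq:Gbound}
G_\beta(K)\le(2K)^{-1/2}+(\beta K)^{-1}.
\end{equation}

\subsection{Main inputs and the proofs of Theorems \ref{thm:main} and \ref{thm:var}}

We now list four propositions and deduce the theorems from them. Recall that a probability measure $\mu$ is log-concave if $\mu(\theta A+(1-\theta)B)\ge\mu(A)^\theta\mu(B)^{1-\theta}$ for all compact sets $A,B$ and all $\theta\in(0,1)$. Measures with a log-concave density have this property, and it is preserved by affine images and weak limits; see \cite{Pre73,Bor74} or \cite[Section 4.2]{HY26}.

\begin{proposition}\label{prop:ref}
There is a $T$-invariant probability measure $\nu$ on $\Omega$ such that $\PP_N$ is the law of $\{j+X+u_j:j\in\Z\}$, where $u\sim\nu$ and $X$ is independent and uniform on $[0,N)$. There is also a $T$-invariant log-concave probability measure $\mu$ on $\Omega$ with
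\[
(1+\delta_N)^{-1}\mu\le\nu\le(1+\delta_N)\mu,
\]
where $\delta_N$ depends only on $N$ and $\beta$, and $\delta_N\to0$ as $N\to\infty$.
\end{proposition}

From now on $N$ is large enough that $\delta_N\le1$. Let $\mathsf B_N=\{q\in\frac{2\pi}N\Z:0<|q|<\pi\}$, and define
\[
\sigma_n^2=\E_\mu Y_n^2,\qquad
\kappa_n=\Big(\E_\mu\frac1{w''(D_n)}\Big)^{-1},\qquad
K_N(q)=\sum_{1\le n<N/2}4\kappa_n\sin^2(qn/2).
\]

\begin{proposition}\label{prop:harm}
For every $n\ge0$,
\[
\sigma_n^2\le\frac1N\sum_{q\in\mathsf B_N}4\sin^2(qn/2)\,G_\beta(K_N(q)).
\]
\end{proposition}

Section \ref{sec:lc} contains the proofs of Propositions \ref{prop:ref} and \ref{prop:harm}. The constants $\kappa_n$ depend on the unknown measure $\mu$. We control them with the following first-moment form of \cite[Lemma 1.11]{HY26}.

\begin{lemma}\label{lem:upgrade}
There are absolute constants $C_0,c_0>0$ with the following property. If $Y$ is a log-concave real random variable and $\E|Y|\le a$ for some $a>0$, then $\PP(|Y|\ge ta)\le C_0e^{-c_0t}$ for $t\ge0$, and $\|Y\|_p\le C_0pa$ for $p\ge1$.
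\end{lemma}

\begin{proof}
Borell's lemma \cite[Lemma 3.1]{Bor74} states that a symmetric convex set $A$ of measure $\theta>1/2$ satisfies $\PP(Y\notin tA)\le\theta((1-\theta)/\theta)^{(t+1)/2}$ for $t\ge1$. Take $A=[-4a,4a]$, so that $\theta\ge3/4$ by Markov's inequality. This gives the tail bound, and integration gives the moment bound.
\end{proof}

\begin{corollary}\label{cor:springs}
For $q\in\mathsf B_N$ and $n\ge0$, we have $K_N(q)\ge c_s\Lambda(|q|)$ and $\sigma_n^2\le Cn$. For $1\le n<N/2$, we have $\kappa_n\ge(1+Cn^{-1/2})^{-s-2}W''(n)$.
\end{corollary}

\begin{proof}
Since $w''\ge W''$ on $(0,N)$,
\begin{equation}\label{eq:kappa}
\kappa_n\ge g(s+1)/\E_\mu D_n^{s+2}.
\end{equation}
Under $\mu$, the variable $D_n$ is positive and log-concave with mean $n$. Lemma \ref{lem:upgrade} therefore gives $\kappa_n\ge c_sW''(n)$. If $q\in\mathsf B_N$ and $n\le\pi/|q|$, then $n<N/2$ and $|\sin(qn/2)|\ge|q|n/\pi$. Keeping only these terms gives $K_N(q)\ge c_s\Lambda(|q|)\ge c_sgq^2$.

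By \eqref{eq:Gbound}, it follows that $G_\beta(K_N(q))\le Cq^{-2}$. Proposition \ref{prop:harm} then gives $\sigma_n^2\le CN^{-1}\sum_q\min(n^2,q^{-2})\le Cn$. Finally, Lemma \ref{lem:upgrade} applied to $Y_n$ shows that $\|D_n\|_{s+2}\le n+C\sqrt n$, and we insert this in \eqref{eq:kappa}.
\end{proof}

\begin{proposition}\label{prop:count}
For $R>0$ and $m=\lfloor R\rfloor$,
\[
\Var_N(\cN_R)\le(1+\delta_N)\sigma_m^2+C(1+\sigma_m)^{9/5}.
\]
\end{proposition}

This is proved in Section \ref{sec:count}. The last input measures the cost of deforming the gas. For a smooth function $\xi$ on $\mathbb T$, let $Z_\xi=\sum_j\xi(x_j)\partial_{x_j}$.

\begin{proposition}\label{prop:deform}
Let $s\ge0$. There is a function $\Phi:(0,\infty)\to(0,\infty)$, independent of $N$, with the following properties.
\begin{enumerate}
\item $\Phi(k)\le C\Lambda(k)$ for $k\le1$, and $\Phi(k)\le Ck^4$ for $k\ge1$. If $s\le1$, then $\limsup_{k\downarrow0}\Phi(k)/K(k)\le1$.
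\item Put $I=\beta\Phi$ if $\beta<\infty$, and $I=\sqrt{2\Phi}$ if $\beta=\infty$. Let $\xi(x)=a_0+\sum_ka_k\cos(kx)$ be smooth, where $k$ runs over the positive elements of $\frac{2\pi}N\Z$. Then every smooth real symmetric function $F$ on $\mathbb T^N$ satisfies
\[
(\E_NZ_\xi F)^2\le\frac N2\sum_ka_k^2I(k)\cdot\Var_N(F).
\]
\end{enumerate}
\end{proposition}

Section \ref{sec:deform} is devoted to Proposition \ref{prop:deform}.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Assume \eqref{eq:C}. Proposition \ref{prop:harm}, Corollary \ref{cor:springs} and \eqref{eq:Gbound} give
\[
\sigma_n^2\le\frac{C_s}N\sum_{q\in\mathsf B_N}\Big(g^{-1/2}|q|^{-(1+s)/2}+(\beta g)^{-1}|q|^{-1-s}\Big)\le C_s\alpha^2 .
\]
Indeed, \eqref{eq:C} says that each power occurring with a nonzero coefficient is integrable at the origin. Lemma \ref{lem:upgrade} and the bound $\nu\le2\mu$ give the first estimate in \eqref{eq:tails}. The expectation in the second estimate equals $N^{-1}\sum_{n=0}^{N-1}\E_\nu\cos(2\pi Y_n)$, which is at least $1-4\pi^2\max_n\sigma_n^2$.

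Let $\PP$ be a limit state and put $c_R=\cN_R-R$. By Proposition \ref{prop:count} and Fatou's lemma, $(c_R)_{R>0}$ is bounded in $L^2(\PP)$. We now use the coboundary argument of \cite{AGL01}. The averages $\eta_M=M^{-1}\int_0^Mc_R\,dR$ have a weak limit point $\eta$ in $L^2(\PP)$. The identity $c_R\circ\tau_a=c_{R+a}-c_a$ gives $\|\eta_M\circ\tau_a-\eta_M+c_a\|_2\le Ca/M$ for $a>0$. Hence $\eta\circ\tau_a=\eta-\cN_a+a$. Since $\cN_a$ is an integer, $f=e^{2\pi\im\eta}$ satisfies $f\circ\tau_a=e^{2\pi\im a}f$ for $a>0$, and therefore for all $a$. This proves (1).

Now suppose that \eqref{eq:C} fails. Then $s\ge0$, and $s\ge1$ if $\beta=\infty$. By \eqref{eq:Lambda} and Proposition \ref{prop:deform}(1),
\[
I(k)\le CJ(k),\qquad J(k)=k\sqrt{\log(2+1/k)}+k^4 .
\]
We first construct local translations of small cost. Let $\chi$ be smooth and even, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. Put $\chi_m(x)=\chi(2^{-m}x)$ and $\xi=M^{-1}\sum_{m=M+1}^{2M}\chi_m$. Write $\widehat\xi(k)=\int\xi(x)e^{-\im kx}dx$. For $1\le m\le m'$,
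\[
\int_0^\infty|\widehat\chi_m\widehat\chi_{m'}|\,J\,dk\le C2^m\int_0^\infty2^{m'}|\widehat\chi(2^{m'}k)|\,J(k)\,dk\le C2^{m-m'}\sqrt{m'} .
\]
Summing over $m$ and $m'$ gives $\int_0^\infty\widehat\xi^{\,2}J\,dk\le CM^{-1/2}$.

For large $N$ we regard $\xi$ as a function on $\mathbb T$, with coefficients $a_k=2\widehat\xi(k)/N$. Let $\vartheta_a$ be its flow, acting on all particles. Since $\frac d{da}\E_NF\circ\vartheta_a=\E_NZ_\xi(F\circ\vartheta_a)$, Proposition \ref{prop:deform}(2) shows that every smooth real symmetric $F$ with $|F|\le1$ satisfies
\[
|\E_NF\circ\vartheta_a-\E_NF|\le C|a|\Big(\frac1N\sum_{k>0}\widehat\xi(k)^2J(k)\Big)^{1/2}.
\]
Call $F$ \emph{local} if it is a bounded smooth function of finitely many sums $\sum_jf_i(x_j)$ with $f_i\in C_c^\infty(\R)$. Local functions are vaguely continuous and are dense in $L^2(\PP)$. Letting $N\to\infty$, we obtain
\begin{equation}\label{eq:cheap}
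|\E F\circ\vartheta_a-\E F|\le C|a|M^{-1/4}
\end{equation}
in every limit state $\PP$, for every real local $F$ with $|F|\le1$.

Suppose that $f\circ\tau_a=e^{\im\lambda a}f$ for all $a$, with $\lambda\ne0$. Replacing $f$ by $f/|f|$ on $\{f\ne0\}$, we may assume $|f|\le1$. Fix $\varepsilon>0$. Choose a local $A$ with $|A|\le1$ and $\|A-f\|_2\le\varepsilon$, depending only on the points in some interval $[-R,R]$. Let $a=\pi/|\lambda|$, take $M$ with $2^M>R+a$, and put $L=2^{2M+1}+R$. Then $A\circ\vartheta_a=A\circ\tau_{-a}$, while $A\circ\tau_L$ is unchanged by $\vartheta_a$. For $F=\operatorname{Re}\big(e^{\im\lambda L}A\cdot\overline{A\circ\tau_L}\big)$, this gives
\[
\E F\ge\|f\|_2^2-2\varepsilon,\qquad \E F\circ\vartheta_a\le-\|f\|_2^2+2\varepsilon .
\]
We let $M\to\infty$ in \eqref{eq:cheap} and then $\varepsilon\to0$. It follows that $f=0$, which proves (2).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:var}]
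By \eqref{eq:Lambda} and \eqref{eq:KLambda}, the function $G_\beta(K(k))$ is not integrable at $0$. The Riemann--Lebesgue lemma then gives $\cV(R)\to\infty$. For any fixed $\delta>0$, the region $\delta\le|k|\le\pi$ contributes a bounded amount to $\cV(R)$, so only small $k$ matters.

We start with the upper bound. Let
\[
K_*(q)=\sum_{n\ge1}4(1+Cn^{-1/2})^{-s-2}W''(n)\sin^2(qn/2),
\]
with $C$ from Corollary \ref{cor:springs}. This series converges uniformly, and $K_N$ is at least its partial sum over $n<N/2$. For fixed $m$, the summands in Proposition \ref{prop:harm} for $\sigma_m^2$ are bounded by $Cm^2$. Therefore
\[
\limsup_{N\to\infty}\sigma_m^2\le\frac1{2\pi}\int_{-\pi}^\pi4\sin^2(qm/2)\,G_\beta(K_*(q))\,dq .
\]
Since $s\le1$, we have $K(q)/q^2\to\infty$ as $q\to0$. Thus finitely many terms of the series are negligible, and $K_*(q)/K(q)\to1$. The monotonicity of $KG_\beta(K)$ now shows that the right side is at most $(1+o(1))\cV(m)$ as $m\to\infty$. By Minkowski's inequality, $\cV(R)^{1/2}-\cV(\lfloor R\rfloor)^{1/2}$ is bounded. Proposition \ref{prop:count} completes the upper bound.

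For the lower bound, let $S_N(k)=N^{-1}\E_N|\sum_je^{\im kx_j}|^2$. Apply Proposition \ref{prop:deform}(2) with $\xi=\cos(kx)$ and $F=\sum_j\sin(kx_j)$. Translation invariance gives $\E_NZ_\xi F=kN/2$ and $\Var_NF=NS_N(k)/2$. Hence $S_N(k)\ge k^2/I(k)$. Expanding the indicator of $[0,R)$ in a Fourier series, we find for $N>R$ that
\[
\Var_N(\cN_R)=\frac2N\sum_{k>0}\frac{4\sin^2(kR/2)}{k^2}S_N(k)\ge\frac2N\sum_{k>0}\frac{4\sin^2(kR/2)}{I(k)},
\]
where $k\in\frac{2\pi}N\Z$. Given $\varepsilon>0$, Proposition \ref{prop:deform}(1) provides $\delta>0$ such that $1/I(k)\ge(1-\varepsilon)G_\beta(K(k))$ for $0<k\le\delta$. Thus $\liminf_N\Var_N(\cN_R)\ge(1-\varepsilon)\cV(R)-C_\delta$, as required.

Finally, let $s=1$ and $\beta=\infty$. Then $K(k)\sim2gk^2\log(1/k)$ as $k\downarrow0$, and
\[
\cV(R)\sim\frac2\pi\int_{1/R}^{1/2}\frac{dk}{2k\sqrt{g\log(1/k)}}\sim\frac2\pi\sqrt{\frac{\log R}g}.\qedhere
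\]
\end{proof}

\begin{remark}
The same argument applies to the classical gas, whose density is proportional to $\exp(-\beta\sum_{i<j}w(x_i-x_j))$. There $\nu=\mu$ is visibly log-concave. The proof of Proposition \ref{prop:harm} with a single time slice gives the same bound, with $G_\beta(K)$ replaced by $1/(\beta K)$. Corollary \ref{cor:springs} and Proposition \ref{prop:count} use nothing else. Hence Theorem \ref{thm:main}(1) holds for the classical gas with $-1<s<0$ at every temperature, with $\alpha^2=1/(\beta g)$. The transitions seen in \cite{Lel23} therefore cannot be a restoration of translation symmetry in these limit states.
\end{remark}

\subsection{Outline of the rest of the paper}
In Section \ref{sec:lc} we represent the gas by Brownian loops in a simplex and prove Propositions \ref{prop:ref} and \ref{prop:harm}. In Section \ref{sec:count} we pass from spacings to particle counts, which gives Proposition \ref{prop:count}. In Section \ref{sec:deform} we bound the energy of a deformed state and prove Proposition \ref{prop:deform}.

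\section{Log-concavity and harmonic comparison: Proofs of Propositions \ref{prop:ref} and \ref{prop:harm}}\label{sec:lc}

Because $N$ is odd, each pair of particles occurs exactly once in the expression
\begin{equation}\label{eq:V}
V(u)=\sum_{j=1}^N\ \sum_{1\le n<N/2}w(D_{j,n})
\end{equation}
for the potential energy. On $\Omega$, the function $V$ is smooth, strictly convex, bounded below and $T$-invariant. Let $h=-\Delta_{\mathsf E}+V$ on $\Omega$, with Dirichlet boundary conditions. For $\beta<\infty$, let $p_\beta(u,v)$ be the Feynman--Kac kernel of $e^{-\beta h}$. The ground state $\psi_0$ of $h$ is unique, positive and $T$-invariant. We define
\[
\mu(du)\propto p_\beta(u,u)\,du\quad\text{if }\beta<\infty,\qquad\qquad \mu(du)\propto\psi_0(u)^2\,du\quad\text{if }\beta=\infty .
\]

\subsection{Discretization of the paths}

Let $\beta<\infty$, $M\ge1$ and $\ell=\beta/M$. Let $\mu^M$ be the probability measure on $\Omega^{\Z/M\Z}$ with density proportional to $e^{-U}$, where
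\[
U(u^0,\dots,u^{M-1})=\sum_{t\in\Z/M\Z}\Big(\frac{|u^{t+1}-u^t|^2}{4\ell}+\ell V(u^t)\Big).
\]
The next lemma follows the treatment of the killed Ornstein--Uhlenbeck kernel in \cite[Section 4.2]{HY26}.

\begin{lemma}\label{lem:disc}
For $\beta<\infty$, the law of $u^0$ under $\mu^M$ converges to $\mu$ in total variation as $M\to\infty$. The measure $\mu$ for $\beta=\infty$ is the limit in total variation of the measures for $\beta<\infty$. In all cases $\mu$ is log-concave.
\end{lemma}

\begin{proof}
Let $B$ be the Brownian bridge in $\mathsf E$ with generator $\Delta_{\mathsf E}$, running from $u\in\Omega$ back to $u$ in time $\beta$. The density of $u^0$ at $u$ is proportional to the expectation of
\[
\prod_{t=0}^{M-1}\mathbf 1_\Omega(B_{t\ell})\,e^{-\ell V(B_{t\ell})}.
\]
This product is at most $e^{-\beta\inf V}$. If $B$ stays in $\Omega$, it converges to $\exp(-\int_0^\beta V(B_r)\,dr)$. If $B$ leaves $\overline\Omega$, it vanishes for all large $M$. The remaining paths form a null set, since each $D_{j,1}(B)$ is a one-dimensional Brownian bridge, whose minimum has no atom at $0$. As $\Omega$ is bounded, dominated convergence gives the first claim.

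The second claim follows from the expansion of $p_\beta(u,u)$ in eigenfunctions of $h$, because the lowest eigenvalue is simple. Finally, $U$ is convex and $\Omega^{\Z/M\Z}$ is convex. Hence $\mu^M$ is log-concave, and so are its marginals and their limits.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:ref}]
An antisymmetric function on $\mathbb T^N$ is determined by its restriction to the region $\{x_1<\dots<x_N<x_1+N\}$. In the coordinates $(X,u)$ this region is $\R\times\Omega$, and the relabeling $(x_1,\dots,x_N)\mapsto(x_2,\dots,x_N,x_1+N)$ becomes $(X,u)\mapsto(X+1,Tu)$. A cycle of odd length is an even permutation, so the restrictions are exactly the functions invariant under this map. Antisymmetric $H^1$ functions correspond to $H^1$ functions with zero boundary trace. Thus $H$ is the operator
\[
-N^{-1}\partial_X^2+h
\]
on the quotient of $\R\times\Omega$ by the relabeling.

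For $\beta=\infty$, the unique ground state is $(X,u)\mapsto\psi_0(u)$. We take $\nu=\mu$ and $\delta_N=0$.

For $\beta<\infty$, the method of images shows that the diagonal of the kernel of $e^{-\beta H}$ is proportional to
\[
\sum_{m\in\Z}e^{-Nm^2/(4\beta)}\,p_\beta(u,T^mu).
\]
This does not depend on $X$ and is $T$-invariant. Let $\nu$ be the corresponding probability measure on $\Omega$. The semigroup property and the Cauchy--Schwarz inequality give
\[
0\le p_\beta(u,T^mu)\le p_\beta(u,u)^{1/2}p_\beta(T^mu,T^mu)^{1/2}=p_\beta(u,u).
\]
The comparison with $\mu$ follows, with $\delta_N=2\sum_{m\ge1}e^{-Nm^2/(4\beta)}$.

In both cases $X$ is uniform on the fundamental interval $[0,1)$ and independent of $u$. Since $\nu$ is $T$-invariant, taking $X$ uniform on $[0,N)$ produces the same point process. Lemma \ref{lem:disc} gives the log-concavity of $\mu$.
\end{proof}

\subsection{The harmonic comparison}

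We use the following form of the Brascamp--Lieb inequality \cite{BL76,BoL00}. Let $U$ be $C^2$ with positive definite Hessian on an open convex subset of a Euclidean space. Under the probability measure proportional to $e^{-U}$ on that set, every linear function satisfies
\begin{equation}\label{eq:BL}
\Var(b\cdot u)\le\E\big[b\cdot(\Hess U)^{-1}b\big].
\end{equation}

\begin{proof}[Proof of Proposition \ref{prop:harm}]
Let $\beta<\infty$ and work under $\mu^M$. For $\zeta\in\mathsf E^{\Z/M\Z}$,
\[
\zeta\cdot(\Hess U)\zeta=\sum_{t,j}\frac{(\zeta^{t+1}_j-\zeta^t_j)^2}{2\ell}+\ell\sum_{t,j}\ \sum_{1\le n<N/2}w''(D^t_{j,n})\,(\zeta^t_{j+n}-\zeta^t_j)^2 .
\]
We write this as $\sum_ec_e\,L_e(\zeta)^2$, with deterministic linear forms $L_e$ and positive random coefficients $c_e$.

\medskip\noindent\textbf{Step 1.} We replace each coefficient by its harmonic mean $\bar c_e=1/\E[1/c_e]$. Let $\bar A$ be the operator on $\mathsf E^{\Z/M\Z}$ with quadratic form $\sum_e\bar c_eL_e^2$. Given $b$ in this space, put $y=\bar A^{-1}b$. By the Cauchy--Schwarz inequality,
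\[
(b\cdot\zeta)^2=\Big(\sum_e\bar c_eL_e(y)L_e(\zeta)\Big)^2\le\Big(\sum_e\frac{\bar c_e^2}{c_e}L_e(y)^2\Big)\ \zeta\cdot(\Hess U)\zeta .
\]
Taking the supremum over $\zeta$ gives $b\cdot(\Hess U)^{-1}b\le\sum_e\bar c_e^2L_e(y)^2/c_e$. The expectation of the right side is $y\cdot\bar Ay$. By \eqref{eq:BL},
\begin{equation}\label{eq:Abar}
\Var(b\cdot u)\le b\cdot\bar A^{-1}b .
\end{equation}

\medskip\noindent\textbf{Step 2.} We diagonalize $\bar A$ and pass to the limit. The measure $\mu^M$ is invariant under shifts of $t$ and of $j$. Hence $\bar A$ is the Fourier multiplier
\[
2\ell^{-1}\sin^2(\pi r/M)+\ell K_N^M(q),\qquad -M/2<r\le M/2,\quad q\in\mathsf B_N,
\]
where $K_N^M$ is defined as $K_N$, with the law of $u^0$ in place of $\mu$. The variable $u^0_n-u^0_0$ is centered, and \eqref{eq:Abar} gives
\[
\E(u^0_n-u^0_0)^2\le\frac1N\sum_{q\in\mathsf B_N}4\sin^2(qn/2)\cdot\frac1\beta\sum_{-M/2<r\le M/2}\frac1{2\ell^{-2}\sin^2(\pi r/M)+K_N^M(q)} .
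\]
For fixed $N$, the functions $Y_n^2$ and $1/w''(D_n)$ are bounded on $\Omega$. By Lemma \ref{lem:disc}, the left side tends to $\sigma_n^2$ and $K_N^M\to K_N$ as $M\to\infty$. Since $|\sin(\pi r/M)|\ge2|r|/M$, dominated convergence shows that the last factor tends to
\[
\frac1\beta\sum_{r\in\Z}\frac1{2\pi^2r^2/\beta^2+K_N(q)}=G_\beta(K_N(q)).
\]
This proves the claim for $\beta<\infty$. Letting $\beta\to\infty$ at fixed $N$, again by Lemma \ref{lem:disc}, proves it for the ground state.
\end{proof}

\section{From spacings to particle counts: Proof of Proposition \ref{prop:count}}\label{sec:count}

\begin{proof}[Proof of Proposition \ref{prop:count}]
The number of $j\in\Z$ for which both $x_j$ and $x_{j+n}$ lie in $[0,R)$ is $(\cN_R-n)_+$. Averaging over $X$ gives the Palm--Khinchin identity
\[
\E_N(\cN_R-n)_+=\E_\nu(R-D_n)_+ .
\]
For $z\ge0$ with fractional part $\{z\}$, we have $z+2\sum_{n\ge1}(z-n)_+=z^2+\{z\}(1-\{z\})$. We apply this to $z=\cN_R$ and to $z=R$, and use $\E_N\cN_R=R$. The result is
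\[
\Var_N(\cN_R)\le\frac14+2\sum_{n\ge1}\big[\E_\nu(R-D_n)_+-(R-n)_+\big].
\]
Put $d_n=|n-R|$. Let $\epsilon_n=1$ if $n<R$, and $\epsilon_n=-1$ otherwise. Since $\E_\nu Y_n=0$, the $n$th bracket equals $\E_\nu(\epsilon_nY_n-d_n)_+$. Hence
\begin{equation}\label{eq:palm}
\Var_N(\cN_R)\le\frac14+2(1+\delta_N)\sum_{n\ge1}\E_\mu(\epsilon_nY_n-d_n)_+ .
\end{equation}

Up to sign, $Y_n-Y_m$ has the law of $Y_{|n-m|}$. Corollary \ref{cor:springs} and Lemma \ref{lem:upgrade} therefore give, under $\mu$,
\[
\|Y_n-Y_m\|_6\le C\sqrt{d_n+1},\qquad \|Y_m\|_6\le C\sigma_m .
\]
Set $L=(1+\sigma_m)^{6/5}$. In the terms of \eqref{eq:palm} with $d_n\le L$, we replace $Y_n$ by $Y_m$, at a total cost of at most $CL^{3/2}$. For every real $y$,
\[
2\sum_{n\ge1}(\epsilon_ny-d_n)_+\le y^2+2|y| .
\]
Twice the sum of these terms is thus at most $\sigma_m^2+2\sigma_m+CL^{3/2}$.

For the terms with $d_n>L$, we use $(y-d)_+\le y^6/d^5$. Their sum is at most
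\[
C\sum_{n:\,d_n>L}\frac{\sigma_m^6+d_n^3}{d_n^5}\le C(\sigma_m^6L^{-4}+1).
\]
All the error terms are bounded by $C(1+\sigma_m)^{9/5}$.
\end{proof}

\section{The cost of deforming the gas: Proof of Proposition \ref{prop:deform}}\label{sec:deform}

Throughout this section $s\ge0$. We first bound the energy and the negative moments of the spacings. We then estimate the second variation of the energy under a sinusoidal flow, and finally convert it into an inequality for observables.

\subsection{A priori estimates}

\begin{lemma}\label{lem:energy}
We have $\langle-\Delta\rangle\le CN$. Moreover, $\E_\nu D_n^{-s}\le Cn^{-s}$ and $\E_\nu D_n^{-2}\le Cn^{-2}$ for all $n\ge1$.
\end{lemma}

\begin{proof}
Since $\sum_{j=1}^N(D_{j,n}-n)=0$, formula \eqref{eq:V} gives
\[
V(u)-V(0)=\sum_{j=1}^N\sum_{1\le n<N/2}b_n(D_{j,n}),\qquad b_n(x)=w(x)-w(n)-w'(n)(x-n)\ge0 .
\]
Thus $H'=H-V(0)$ satisfies $H'\ge-\Delta$.

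Consider the Slater determinant of the translates by $1,\dots,N$ of a fixed smooth function supported in $[-1/4,1/4]$. Its kinetic energy is at most $CN$. On its support $|D_{j,n}-n|\le1/2$. Since $w''(x)\le C\min(x,N-x)^{-s-2}$, it follows that $b_n(D_{j,n})\le Cn^{-s-2}$ there. Hence the lowest eigenvalue of $H'$ is at most $CN$.

For $\beta<\infty$, we get $\Tr e^{-\beta H'}\ge e^{-CN}$. On the other hand, the trace over antisymmetric functions satisfies
\[
\Tr e^{-\beta H'/2}\le\frac1{N!}\Big(\sum_{k\in\frac{2\pi}N\Z}e^{-\beta k^2/2}\Big)^N\le e^{CN}.
\]
Jensen's inequality gives $e^{\beta\langle H'\rangle/2}\le\langle e^{\beta H'/2}\rangle\le e^{CN}$. So $\langle H'\rangle\le CN$ for every $\beta\in(0,\infty]$. In particular, $\langle-\Delta\rangle\le CN$ and $\E_\nu b_1(D_1)\le C$.

If $s>0$, the convexity of $w-W$ on $(0,N)$ gives $b_1(x)\ge(g/s)(x^{-s}-1)-g$. Hence $\E_\nu D_1^{-s}\le C$, and this is trivial for $s=0$. As a function of one coordinate, an antisymmetric wave function vanishes at the positions of the other particles. Hardy's inequality on the intervals between them gives $N\E_\nu D_1^{-2}\le4\langle-\Delta\rangle\le CN$. Finally, $D_n^{-p}\le n^{-p-1}\sum_{j=0}^{n-1}D_{j,1}^{-p}$ for $p\ge0$, by convexity.
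\end{proof}

\begin{lemma}\label{lem:pair}
For $k>0$, let
\[
Q(k)=\sup_N\sum_{n\ge1}\E_\nu\big[4W''(D_n)\sin^2(kD_n/2)\big].
\]
Then $Q(k)\le C\Lambda(k)$ for $k\le1$, and $Q(k)\le Ck^2$ for $k\ge1$. If $s\le1$, then $\limsup_{k\downarrow0}Q(k)/K(k)\le1$.
\end{lemma}

\begin{proof}
The variable inside the $n$th expectation is at most $Ck^2D_n^{-s}$. For $s>1$, Lemma \ref{lem:energy} gives $Q(k)\le Ck^2$, which suffices.

Let $0\le s\le1$, and let $\mathsf G_n=\{|Y_n|\le n^{3/4}/2\}$. By Corollary \ref{cor:springs} and Lemma \ref{lem:upgrade}, $\nu(\mathsf G_n^c)\le Ce^{-cn^{1/4}}$. By Lemma \ref{lem:energy}, $\E_\nu D_n^{-2s}\le C$. The Cauchy--Schwarz inequality shows that the events $\mathsf G_n^c$ contribute at most $Ck^2$ in total.

On $\mathsf G_n$,
\[
W''(D_n)\le(1+Cn^{-1/4})W''(n),\qquad |\sin(kD_n/2)|\le|\sin(kn/2)|+\min(1,kn^{3/4}).
\]
Minkowski's inequality now gives $Q(k)\le(Q_1(k)^{1/2}+Q_2(k)^{1/2})^2+Ck^2$, where
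\[
Q_1(k)=\sum_{n\ge1}4(1+Cn^{-1/4})W''(n)\sin^2(kn/2),\qquad Q_2(k)=C\sum_{n\ge1}W''(n)\min(1,k^2n^{3/2}).
\]
Both sums are bounded, and by \eqref{eq:KLambda} both are at most $C\Lambda(k)$ for $k\le1$. This proves the first two bounds.

As $k\downarrow0$ we have $K(k)/k^2\to\infty$, and hence $Q_1(k)/K(k)\to1$. For $\varepsilon\in(0,1)$, the inequality $n^{3/2}\le\varepsilon^2n^2+C_\varepsilon$ gives $Q_2(k)\le C\Lambda(\varepsilon k)+C_\varepsilon k^2$. By \eqref{eq:Lambda}, $\limsup_{k\downarrow0}Q_2(k)/K(k)\le C\varepsilon^{1+s}$. Letting $\varepsilon\to0$ proves the last assertion.
\end{proof}

\subsection{The second variation of the energy}

Fix a positive $k\in\frac{2\pi}N\Z$ and $\theta\in\R$. Let $\vartheta_\varepsilon$ be the flow of $\xi(x)=\cos(kx+\theta)$ on $\mathbb T$. The unitary operators
\[
(\mathsf U_\varepsilon\Psi)(x)=\Psi(\vartheta_{-\varepsilon}x_1,\dots,\vartheta_{-\varepsilon}x_N)\prod_{j=1}^N\vartheta_{-\varepsilon}'(x_j)^{1/2}
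\]
move the particles along this flow. They preserve antisymmetry and the form domain of $H$. Let $e(\varepsilon)=\langle\mathsf U_\varepsilon^*H\mathsf U_\varepsilon\rangle$, understood in the sense of forms.

\begin{lemma}\label{lem:second}
There is a constant $C_1$, depending only on $s,g,\beta$, such that the function $\Phi(k)=Q(k)+C_1(k^2+k^4)$ satisfies
\[
e(\varepsilon)\le e(0)+\tfrac14N\Phi(k)\,\varepsilon^2+o(\varepsilon^2)\qquad\text{as }\varepsilon\to0\text{ with }N\text{ fixed}.
\]
\end{lemma}

\begin{proof}
Put $r_\varepsilon=1/\vartheta_\varepsilon'$. By a change of variables, the kinetic energy of $\mathsf U_\varepsilon\Psi$ is
\[
\sum_j\int\big|r_\varepsilon(x_j)\,\partial_j\Psi+\tfrac12r_\varepsilon'(x_j)\,\Psi\big|^2 .
\]
We have $r_0=1$. At $\varepsilon=0$ and for $i=1,2$, we also have $|\partial_\varepsilon^ir_\varepsilon|\le Ck^i$ and $|\partial_\varepsilon^ir_\varepsilon'|\le Ck^{i+1}$. The kinetic part of $e$ is therefore $C^2$. By Lemma \ref{lem:energy}, its second derivative at $0$ is at most $Ck^2\langle-\Delta\rangle+Ck^4N\le C(k^2+k^4)N$.

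The potential part of $e$ is $\E_N\sum_{i<j}w(\vartheta_\varepsilon x_i-\vartheta_\varepsilon x_j)$. For $|\varepsilon|\le1$, the first two derivatives of a summand are bounded by $C_{N,k}(1+d^{-s})$, where $d$ is the distance between $x_i$ and $x_j$ in $\mathbb T$. This is integrable by Lemma \ref{lem:energy}. So the potential part is $C^2$ as well, and its second derivative at $0$ is
\[
\E_N\sum_{i<j}\Big[w''(x_i-x_j)\big(\xi(x_i)-\xi(x_j)\big)^2+w'(x_i-x_j)\big((\xi\xi')(x_i)-(\xi\xi')(x_j)\big)\Big].
\]

The state is translation invariant, so both parts of $e$ are independent of $\theta$. Replacing $\theta$ by $\theta+\pi$ reverses the flow, and hence $e'(0)=0$. Averaging the last display over $\theta$ removes the term with $w'$ and leaves
\[
\E_N\sum_{i<j}2w''(x_i-x_j)\sin^2\frac{k(x_i-x_j)}2=\frac N2\sum_{n\ge1}\E_\nu\big[4W''(D_n)\sin^2(kD_n/2)\big]\le\frac N2Q(k).
\]
In the equality we unfolded the series defining $w''$. The terms with $n\in N\Z$ vanish because $kN\in2\pi\Z$. Thus $e''(0)\le N\Phi(k)/2$ for a suitable $C_1$.
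\end{proof}

\subsection{Proof of Proposition \ref{prop:deform}}

\begin{proof}[Proof of Proposition \ref{prop:deform}]
Take $\Phi$ from Lemma \ref{lem:second}. Part (1) follows from Lemma \ref{lem:pair}, since $k^2\le C\Lambda(k)$ for $k\le1$, and $k^2=o(K(k))$ when $s\le1$. We prove part (2) in three steps. In the first two, $\xi(x)=\cos(kx)$. We assume $\E_NF=0$, and we use that
\[
\langle\mathsf U_\varepsilon^*F\mathsf U_\varepsilon\rangle=\E_NF\circ\vartheta_\varepsilon=\varepsilon\,\E_NZ_\xi F+o(\varepsilon).
\]

\medskip\noindent\textbf{Step 1.} Let $\beta<\infty$. Conjugation by $\mathsf U_\varepsilon$ does not change the entropy of the Gibbs state. For $y\in\R$, the Gibbs variational principle and the Golden--Thompson inequality therefore give
\[
y\,\E_NF\circ\vartheta_\varepsilon-\beta\big(e(\varepsilon)-e(0)\big)\le\log\frac{\Tr e^{-\beta H+yF}}{\Tr e^{-\beta H}}\le\log\E_Ne^{yF}.
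\]
Set $y=t\varepsilon$, divide by $\varepsilon^2$ and let $\varepsilon\to0$. By Lemma \ref{lem:second},
\[
t\,\E_NZ_\xi F\le\tfrac14\beta N\Phi(k)+\tfrac12t^2\Var_NF\qquad\text{for all }t\in\R .
\]
Optimizing in $t$ gives $(\E_NZ_\xi F)^2\le\frac N2\beta\Phi(k)\Var_NF$.

\medskip\noindent\textbf{Step 2.} Let $\beta=\infty$. Let $\Psi$ be the real normalized ground state, with energy $E_0$, and put
\[
\Upsilon=\sum_j\big(\xi(x_j)\partial_j+\tfrac12\xi'(x_j)\big)\Psi .
\]
Since $\Psi\in H^1$, we have $\mathsf U_\varepsilon\Psi=\Psi-\varepsilon\Upsilon+o(\varepsilon)$ in $L^2$. Hence $\E_NZ_\xi F=-2(\Upsilon,F\Psi)$, and
\[
(\E_NZ_\xi F)^2\le4\|\Upsilon\|^2\Var_NF .
\]
To bound $\|\Upsilon\|$, let $F_0=k^{-1}\sum_j\sin(kx_j)$. The commutator of $H$ with $F_0$ gives $(H-E_0)F_0\Psi=-2\Upsilon$. Let $m_p$ be the $p$th moment of the spectral measure of $H-E_0$ in the vector $F_0\Psi$. Then
\[
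m_1=\E_N|\nabla F_0|^2=N/2,\qquad m_2=4\|\Upsilon\|^2,\qquad m_3=4\|(H-E_0)^{1/2}\Upsilon\|^2 .
\]
The form of $H-E_0$ is lower semicontinuous, and its value at $\mathsf U_\varepsilon\Psi-\Psi$ is $e(\varepsilon)-e(0)$. Lemma \ref{lem:second} thus gives $m_3\le N\Phi(k)$. By the Cauchy--Schwarz inequality,
\[
4\|\Upsilon\|^2=m_2\le\sqrt{m_1m_3}\le\frac N2\sqrt{2\Phi(k)} .
\]

\medskip\noindent\textbf{Step 3.} Let $\xi=a_0+\sum_ka_k\cos(kx)$ be general. Expand the function $a\mapsto F(x_1+a,\dots,x_N+a)$ in a Fourier series. For $k>0$, let $F^{(k)}(x)$ be the sum of the coefficients with frequencies $k$ and $-k$. These functions are smooth, real and symmetric. By translation invariance, they are centered and mutually orthogonal, and $\sum_k\Var_NF^{(k)}\le\Var_NF$. For the same reason, $\E_NZ_1F=0$ and $\E_NZ_{\cos(k\cdot)}F=\E_NZ_{\cos(k\cdot)}F^{(k)}$. Steps 1 and 2 now yield
\[
|\E_NZ_\xi F|\le\sum_k|a_k|\Big(\frac N2I(k)\Var_NF^{(k)}\Big)^{1/2}\le\Big(\frac N2\sum_ka_k^2I(k)\Big)^{1/2}(\Var_NF)^{1/2}.\qedhere
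\]
\end{proof}

\end{document}
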